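\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\newcommand\g{\gamma}
\newcommand\G{\Gamma}
\newcommand\e{\varepsilon}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Hn}{{\mathbb{H}^n}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\bx}{\hfill$\square$\vspace{.5cm}}

\begin{document}

\title{Moments of the error term in the\\ hyperbolic lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the points of a lattice orbit in a ball of radius $\cosh^{-1}X$ in hyperbolic $n$-space.
For $n>512$, every lattice, and every pair of centers, we show that the root mean square of the
error term over the radius is $O(X^{n-2+\e})$. The same bound holds for the $p$-th moment when
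$n>128p^2$. The exponent $n-2$ cannot be lowered.
\end{abstract}

\section{Introduction}\label{sec:intro}

The hyperbolic lattice point problem asks for the number of points of an orbit $\G w$ in a large
ball with center $z$. If $n$ denotes the dimension and $X$ the hyperbolic cosine of the radius, this
number grows like $X^{n-1}$, and the small eigenvalues of the Laplacian furnish an explicit main
term. Two methods are available for the study of the remainder. The spectral method applies to every
lattice $\G$. It gives Selberg's bound $X^{2/3}$ in the plane \cite[chapter 12]{iwaniec}, and the
bound $X^{n-2+2/(n+1)}$ of Lax-Phillips \cite{laxphillips} and Levitan \cite{levitan} in general.
The other, the analytic theory of quadratic forms, is confined to arithmetic groups. Those groups
also mark the limit of what can be true, because for them a single distance may occur $X^{n-2}$
times; cf.\ \cite{phillipsrudnick}. For $n\geq 3$ one therefore hopes for the bound $X^{n-2+\e}$,
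for all lattices and all centers.

A natural test of this expectation is to average over the radius while the centers stay fixed. In
the plane, Chamizo \cite{chamizo} obtained the optimal exponent $1/2$ for the mean square, and
Cherubini \cite{cherubini} sharpened the logarithmic factor. For Euclidean convex bodies the
corresponding mean square problem was solved by Iosevich-Sawyer-Seeger \cite{iss}. In hyperbolic
space of higher dimension, however, the spectral argument leads only to the exponent $n-2+1/n$.
Square root cancellation, i.e., the exponent $(n-1)/2$, is known on average over the centers
\cite{hillparnovski} and is the subject of the recent preprints \cite{chatzakosdimakis,voskou}. For
$n\geq 4$ it cannot hold at every pair of centers, not even for cocompact groups.

Our main result, theorem~\ref{mainthm}, settles the mean square problem in all sufficiently large
dimensions. It establishes the optimal exponent $n-2$ for every lattice and every pair of centers,
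and does the same for the moments of order up to a constant multiple of $\sqrt n$. We do not prove
the corresponding bound for each individual radius, and the dimensions we require are surely much
larger than necessary.

We use spectral theory only for low frequencies. At high frequencies we cut the geodesic segments
from $z$ to $\G w$ at their midpoints, which turns the relevant exponential sum into a pairing of
two measures lying near the light cone. Bilinear decompositions of this kind are familiar from the
work of Bourgain-Kontorovich \cite{bourgainkontorovich}. The main step is to show that such a
pairing can be large only at few frequencies. Its analytic input is the decoupling theorem of
Bourgain-Demeter \cite{bourgaindemeter}. We also borrow two ideas: the distinction between popular
and unpopular differences, as in Gowers' proof of the Balog-Szemer\'edi theorem \cite{gowers}, and
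the principle of Bentkus-G\"otze \cite{bentkusgotze} that two resonant frequencies must be either
very close or far apart. Their form of this principle depends on the additive structure of $\Z^n$.
Lemma~\ref{lem:tworatios} below is a substitute which needs only a separation property.

\section{Statement of the main theorem}\label{sec:mainthm}

We write vectors in $\R^{n+1}$ as $x=(x_0,\vec x\,)$, and realize hyperbolic space as
\begin{equation}\label{hyperboloid}
\Hn\ =\ \{\,x\mid \langle x,x\rangle=1,\ x_0>0\,\}\,,\qquad
\langle x,y\rangle\ =\ x_0y_0-\vec x\cdot\vec y\,.
\end{equation}
Then $\langle x,y\rangle$ is the hyperbolic cosine of the distance from $x$ to $y$. Throughout,
$d=n-1$ denotes the dimension of the sphere at infinity $S^d$, and $e(t)=e^{2\pi it}$. We let $\G$
be a lattice in the identity component of $SO(n,1)$. It need not be cocompact, torsion free, or
arithmetic. We fix $z,w\in\Hn$ and define
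\begin{equation}\label{count}
u_\g\ =\ \langle z,\g w\rangle\,,\qquad N(Y)\ =\ \#\{\,\g\in\G\mid u_\g\leq Y\,\}\,.
\end{equation}

Below $d^2/4$, the spectrum of the nonnegative Laplacian $\Delta$ on $L^2(\G\backslash\Hn)$ consists
of finitely many eigenvalues \cite{laxphillips}. We write them as $s_j(d-s_j)$, with
$d=s_0>s_1\geq s_2\geq\dots>d/2$, and choose real orthonormal eigenfunctions $\psi_j$. The main term
and the error term are
\begin{equation}\label{mainterm}
M(Y)\ =\ \sum_{s_j>d-1}c(s_j)\,\psi_j(z)\,\psi_j(w)\,Y^{s_j}\,,\qquad E(Y)\ =\ N(Y)-M(Y)\,,
\end{equation}
where $c(s)=s^{-1}\int_{S^d}(1+\omega_1)^{s-d}\,d\omega$, with $d\omega$ the surface
measure.\footnote{It is customary to include all the $s_j$ in $M(Y)$. The terms we have left out are
$O(Y^{n-2})$, so the choice does not affect our results.} The term $j=0$ is asymptotic to the volume
of the ball divided by $\vol(\G\backslash\Hn)$.

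Two arithmetic groups show how large $E$ can be. First let $\G$ consist of the integral matrices,
and let $z=w=(1,0,\dots,0)$. Then $u_\g$ is the upper left entry of $\g$, hence an integer. Thus $N$
is constant between consecutive integers, whereas $M'(Y)\asymp Y^{n-2}$, and consequently
\begin{equation}\label{lowerbound}
\frac1X\int_X^{2X}|E(Y)|\,dY\ \gg\ X^{n-2}\,.
\end{equation}
For a cocompact example, take the automorphisms of $\sqrt2\,x_0^2-|\vec x|^2$ with entries in
$\Z[\sqrt2]$, and again place $z=w$ on the $x_0$-axis. The conjugate form is definite, so the Galois
conjugate of $u_\g\in\Z[\sqrt 2]$ lies in $[-1,1]$. Distinct values of $u_\g$ therefore differ by at
least $1/2$, and (\ref{lowerbound}) follows as before.

\begin{thm}\label{mainthm}
Let $p\geq2$ be an integer, and suppose $n>128\,p^2$. Then for every lattice $\G$, all
$z,w\in\Hn$, and every $\e>0$,
\[
\left(\frac1X\int_X^{2X}|E(Y)|^p\,dY\right)^{1/p}\ \ll\ X^{n-2+\e}\qquad(X\geq1)\,,
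\]
with an implied constant depending only on $\G$, $z$, $w$, $p$, and $\e$.
\end{thm}

In view of (\ref{lowerbound}) the exponent is optimal for each $p$. Let us note some consequences of
the case $p=2$, which applies when $n>512$. By Chebyshev's inequality, $|E(Y)|\leq Y^{n-2+\e}$
outside a set of finite measure with respect to $dY/Y$. It follows that for fixed $0<\e<1$,
\begin{equation}\label{shells}
N(Y+X^\e)-N(Y)\ \sim\ \frac{\vol(S^d)}{\vol(\G\backslash\Hn)}\ X^\e\,Y^{n-2}
\end{equation}
for all $Y\in[X,2X]$ outside a set of measure $o(X)$. In geometric language, almost every spherical
shell of radius $R$ and thickness $e^{-(1-\e)R}$ contains the expected number of orbit points. In
the two examples above, most shells of thickness $o(e^{-R})$ are empty.

To see what has to be proved, think of $E(Y)$ as the Fourier transform of the exponential sum
$\sum e(\alpha u_\g)$, divided by $\alpha$. In the first example this sum has peaks of width $1/X$
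at the rational numbers $\alpha$, and their heights fall off quickly as the denominator grows. For a
general lattice we have no way of locating the peaks, but we can count them. When $n$ is large, the
$J$-th highest peak turns out to be smaller than the trivial bound by a factor of almost $J$. That
is enough for the Hausdorff-Young inequality.

\section{Smoothing the counting function}\label{sec:smoothing}

In this section we extract the main term from the low frequencies, and express the high frequencies
in terms of a pairing of measures. The pairing will be estimated in the two remaining sections. From
now on $d\geq128p^2$, and $X$ is large.

Fix a small $\e>0$ and put $H=X^\e$. Let $b$ be a smooth nondecreasing function, equal to $0$ on
$(-\infty,-1]$ and to $1$ on $[1,\infty)$. We set
\begin{equation}\label{smoothcount}
g(v)\ =\ b(v/H)\,,\qquad N_H(Y)\ =\ \sum_{\g\in\G}g(Y-u_\g)\,.
\end{equation}
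Then $N_H(Y-H)\leq N(Y)\leq N_H(Y+H)$, and $M(Y\pm H)=M(Y)+O(HX^{d-1})$ for $Y\asymp X$. It thus
suffices to bound the $p$-th moment of $N_H-M$ over $[\frac34X,3X]$, and we suppose $Y$ lies in this
interval.

Choose an even $\chi\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$, and define
\begin{equation}\label{multiplier}
m(\alpha)\ =\ \frac{1-\chi(X^{3/4}\alpha)}{2\pi i\alpha}\int_\R b'(v)\,e(-H\alpha v)\,dv\,,\qquad
g_1(v)\ =\ \int_\R m(\alpha)\,e(\alpha v)\,d\alpha\,.
\end{equation}
The difference $g_0=g-g_1$ is the convolution of $g$ with the inverse Fourier transform of
$\chi(X^{3/4}\alpha)$, so $g_0^{(j)}\ll_j X^{-3j/4}$ for $j\geq0$. Also choose a real valued
$W\in C_c^\infty(\frac12,4)$, equal to $1$ on $[\frac23,\frac72]$. Let $W_0$ agree with $1-W$ on
$(-\infty,1]$ and vanish elsewhere. Then
\begin{equation}\label{splitting}
\begin{aligned}
g(Y-u)\ &=\ k(u)+W(u/X)\,g_1(Y-u)\,,\qquad\text{where}\\
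k(u)\ &=\ W_0(u/X)+W(u/X)\,g_0(Y-u)\,.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:low}
$\ \sum_{\g\in\G}k(u_\g)\,=\,M(Y)+O(HX^{d-1})$.
\end{lem}

\pf The sum is the value at $(z,w)$ of the kernel of an operator which is a function of $\Delta$. At
the point $\lambda=s(d-s)$ of the spectrum, this function takes the value
\[
h(s)\ =\ \int_1^\infty k(u)\,\Xi_s(u)\,(u^2-1)^{\frac{d-1}2}\,du\,,\qquad
\Xi_s(u)\ =\ \int_{S^d}\big(u+\omega_1\sqrt{u^2-1}\,\big)^{s-d}\,d\omega\,.
\]
We note that $k$ vanishes for $u\geq4X$, and that $k^{(j)}\ll_j X^{-3j/4}$. On radial functions
$\Delta$ acts as $-(u^2-1)\partial_u^2-nu\,\partial_u$. Hence, if $a$ denotes the least integer
exceeding $n/4$, we have $(1+\Delta)^{2a}k\ll X^a$. For $\operatorname{Re}s=d/2$ the spherical
function satisfies $\Xi_s(u)\ll u^{-d/2}\log 2u$, uniformly in $s$, and therefore
\[
(1+\lambda)^{2a}\,|h(s)|\ \ll\ X^{a+d/2}\log X\ \ll\ X^{d-1}\qquad(\lambda\geq d^2/4)\,.
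\]
Since $2a>n/2$, the local Sobolev inequality shows that $(1+\Delta)^{-a}$, followed by evaluation at
$z$ or at $w$, is a bounded functional on $L^2(\G\backslash\Hn)$. So the spectrum in
$[d^2/4,\infty)$ contributes $O(X^{d-1})$ to the kernel.

For real $s\in(d/2,d]$ we have $\Xi_s(u)\ll_s u^{s-d}$. Thus $h(s_j)\ll X^{d-1}$ when $s_j\leq d-1$.
If $s>d-1$, the derivative of $\int_{S^d}(1+t\omega_1)^{s-d}d\omega$ with respect to $t$ is bounded
on $[0,1]$, because $d>4$. That implies
\[
h(s)\ =\ s\,c(s)\int_1^\infty k(u)\,u^{s-1}\,du\ +\ O(X^{s-2})\,.
\]
We substitute the first line of (\ref{splitting}). The integral of $g(Y-u)u^{s-1}$ equals
$Y^s/s+O(HX^{s-1})$. The integral of $W(u/X)g_1(Y-u)u^{s-1}$ is $O(1)$: the Fourier transform of
$W(u/X)u^{s-1}$ is $O_A(X^s|X\alpha|^{-A})$ for every $A$, and $m(\alpha)=0$ for
$|\alpha|\leq X^{-3/4}$. Hence $h(s_j)=c(s_j)Y^{s_j}+O(HX^{d-1})$ for $s_j>d-1$. \bx

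The lemma, together with (\ref{multiplier}) and (\ref{splitting}), gives
\begin{equation}\label{highpart}
\begin{aligned}
N_H(Y)-M(Y)\ &=\ \int_\R \overline{S(X\alpha)}\,m(\alpha)\,e(\alpha Y)\,d\alpha\ +\ O(X^{d-1+\e})\,,\\
\text{with}\quad S(t)\ &=\ \sum_{\g\in\G}W(u_\g/X)\,e(t\,u_\g/X)\,.
\end{aligned}
\end{equation}

Next we describe the measures in terms of which $S$ will be expressed. Put $P=X^{1/2}$, and let
$\omega(x)=\vec x/|\vec x|\in S^d$ denote the direction of a vector $x$. We call a positive Borel
measure $\mu$ on $\R^{n+1}$ \emph{admissible} if
\begin{equation}\label{admissible}
\begin{aligned}
\text{a)}\ \ &\text{its total mass is at most $1$,}\\
\text{b)}\ \ &\text{it is supported where $\,2\leq x_0\leq3\,$ and $\,\big|x_0-|\vec x|\big|\leq P^{-2}$, and}\\
\text{c)}\ \ &\mu\{\,x\mid|\omega(x)-\omega|\leq r\,\}\ \leq\ r^d\ \ \text{for all $\omega\in S^d$ and $r\geq1/P$.}
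\end{aligned}
\end{equation}
We write $\widehat\mu(v)=\int e(v\cdot x)\,d\mu(x)$, the dot denoting the Euclidean inner product.
The pairing of two admissible measures is the function
\begin{equation}\label{pairing}
\sigma(t)\ =\ \iint e(t\,x\cdot y)\,d\mu(x)\,d\nu(y)\ =\ \int\widehat\mu(ty)\,d\nu(y)\,.
\end{equation}

\begin{lem}\label{lem:unfolding}
There exist admissible measures $\mu_o$, $\nu_o$, parameterized by the points $o$ of a fundamental
domain $\mathcal F$ for $\G$, whose pairings $\sigma_o$ satisfy
\[
S(t)\ =\ X^d\int_{\mathcal F}\int_\R V(\tau)\,\sigma_o(t+\tau)\,d\tau\,do\,.
\]
Here $V(\tau)\ll_A(1+|\tau|)^{-A}$ for every $A$, uniformly in $X$.
\end{lem}

\pf Fix a nonzero, nonnegative $\phi\in C_c^\infty(2,3)$. For $x,y\in\Hn$, the integral
\[
I(u)\ =\ \int_{\Hn}\phi\big(\langle o,x\rangle/P\big)\,\phi\big(\langle o,y\rangle/P\big)\,do
\]
depends only on $u=\langle x,y\rangle$. To compute it, we decompose $o$ along the plane spanned by
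$x,y$ and its orthogonal complement. On the plane we use the coordinates $\langle o,x\rangle=Pa$ and
$\langle o,y\rangle=Pa'$. The other component then ranges over a sphere of radius $r$ in $\R^{n-1}$,
and for $u=Xs$ we find
\[
\begin{aligned}
I(Xs)\ &=\ \frac{\vol(S^{n-2})}{\sqrt{s^2-X^{-2}}}\iint\phi(a)\,\phi(a')\,r^{n-3}\,da\,da'\,,\\
r^2\ &=\ \frac{2aa's-(a^2+a'^2)/X}{s^2-X^{-2}}\,-\,1\,.
\end{aligned}
\]
If $\frac12\leq s\leq4$ and $X$ is large, then $\frac12\leq r^2\leq36$ on the support of the
integrand. It follows that each derivative of $W(s)/I(Xs)$ is bounded uniformly in $X$. Thus
$W(s)/I(Xs)=\int V_0(\tau)e(\tau s)\,d\tau$, where $V_0$ has the decay asserted for $V$. Unfolding
the integral over $\mathcal F$ shows that
\[
S(t)=\int_{\mathcal F}\int_\R V_0(\tau)\sum_{\g,\g'\in\G}
\phi\Big(\frac{\langle o,\g z\rangle}P\Big)\,\phi\Big(\frac{\langle o,\g'w\rangle}P\Big)\,
e\Big((t+\tau)\frac{\langle\g z,\g'w\rangle}{P^2}\Big)\,d\tau\,do\,.
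\]

Let $g_o$ be an isometry taking $o$ to $(1,0,\dots,0)$. We let $\mu_o$ assign the mass
$C^{-1}P^{-d}\phi(\langle o,\g z\rangle/P)$ to the point $g_o\g z/P$, for each $\g$. We define
$\nu_o$ in the same way from $w$, and then reflect it by $\vec y\mapsto-\vec y$. The identity in the
lemma holds with $V=C^2V_0$, and (\ref{admissible}b) is clear. The points $x\in\Hn$ with
$2P\leq x_0\leq3P$ and $|\omega(x)-\omega|\leq r$ form a set whose unit neighborhood has volume
$O(r^dP^d)$, provided $r\geq1/P$. Any unit ball in $\Hn$ contains $\g z$ for only boundedly many
$\g$, and the same is true of $\g w$. So (\ref{admissible}a,c) hold for a suitable
$C=C(\G,z,w)$. \bx

The group $\G$ plays no further role until the last step of the proof.

\section{Popular differences}\label{sec:popular}

We fix admissible measures $\mu$ and $\nu$. In the estimates for these measures, implied constants
depend only on $n$, $p$, and $\e$, and we absorb fixed powers of $P^\e$ into $P^\e$.

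We need the decoupling theorem for the cone \cite[theorem 1.2]{bourgaindemeter}, in the following
form. Let $p_0=2(d+2)/d$ and $0<\delta<1$, and let $\{\omega_i\}$ be a
$\frac12\delta^{1/2}$-separated subset of $S^d$. If the Fourier transform of the Schwartz function
$G_i$ on $\R^{n+1}$ is supported where $1\leq x_0\leq4$, $|x_0-|\vec x||\leq\delta$, and
$|\omega(x)-\omega_i|\leq\delta^{1/2}$, then
\begin{equation}\label{decoupling}
\Big\|\sum_iG_i\Big\|_{p_0}\ \ll\ \delta^{-\e}\Big(\sum_i\|G_i\|_{p_0}^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{lem:restriction}
Let $F=\widehat{f\mu}$, with $|f|\leq1$, and let $B$ be any ball of radius $R$, with
$1\leq R\leq100P^2$. Then, with $Q$ running over the unit lattice cubes that meet $B$,
\[
\sum_Q\,\sup_Q|F|^{5/2}\ \ll\ P^\e\Lambda(R)\,,\qquad
\Lambda(R)\ =_{\text{def}}\ R\,\max(1,R/P)^d\,.
\]
\end{lem}

\pf Since $|F|\leq1$ and $p_0\leq5/2$, we may replace the exponent $5/2$ by $p_0$, and we may
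suppose that $R$ exceeds a large constant. Put $\delta=200/R$, and take a maximal
$\frac12\delta^{1/2}$-separated set $\{\omega_i\}$. Assigning each $x$ to a nearest $\omega_i$, we
split $f\mu$ into $O(R^{d/2})$ measures $\mu_i$. By (\ref{admissible}c), each has total variation
$O(R^{-d/2})$, and variation $O(\min(R,P)^{-d})$ on any ball of radius $1/R$.

Choose a Schwartz function $\zeta$, with $|\zeta|\geq1$ on the ball of radius $2$, whose Fourier
transform is supported in the unit ball. If $v_0$ is the center of $B$, the functions
$G_i(v)=\widehat\mu_i(v)\,\zeta((v-v_0)/R)$ satisfy the hypothesis of (\ref{decoupling}). The
Fourier transform of $G_i$ has $L^1$ norm $O(R^{-d/2})$ and supremum $O(R^{d+2}\min(R,P)^{-d})$.
Hence
\[
\|G_i\|_\infty\ \ll\ R^{-d/2}\,,\qquad \|G_i\|_2^2\ \ll\ R^{d/2+2}\min(R,P)^{-d}\,.
\]
As $p_0-2=4/d$, this gives $\|G_i\|_{p_0}^{p_0}\ll R^{d/2}\min(R,P)^{-d}$. For $G=\sum G_i$ we
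conclude
\[
\|G\|_{p_0}^{p_0}\ \ll\ P^\e\,R^{dp_0/4}\,R^{d/2}\min(R,P)^{-d}\ =\ P^\e\Lambda(R)\,.
\]
The Fourier transform of $G$ is supported in a fixed ball, so $G$ equals its convolution with a
fixed Schwartz function, and $\sum_Q\sup_Q|G|^{p_0}\ll\|G\|_{p_0}^{p_0}$. Finally, $|F|\leq|G|$ on
the cubes in question. \bx

We now fix a frequency $T$, with $1\leq T\leq P^2$, and introduce the abbreviations
\begin{equation}\label{kappa}
F\ =\ \widehat\mu\,,\qquad Z\ =\ \Lambda(T)\,,\qquad
\kappa\ =\ Z\,T^{-(d+2)/2}\ =\ \max(1/T,\,T/P^2)^{d/2}\ \leq\ 1\,.
\end{equation}
For $\frac12\leq\rho\leq2$, we define the \emph{popularity} of a pair $(x,x')$ at the ratio $\rho$
as
\begin{equation}\label{popularity}
r_\rho(x,x')\ =\ \frac{T^{d+2}}Z\ (\mu\times\mu)
\big\{\,(x_1,x_1')\ \big|\ |(x_1-\rho x_1')-(x-\rho x')|\leq1/T\,\big\}\,.
\end{equation}
Choose a smooth function $\Psi\geq0$, supported in the unit ball, whose Fourier transform is
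nonnegative everywhere and at least $1$ on the unit ball. Then
\begin{equation}\label{majorant}
r_\rho(x,x')\ \leq\ \frac1Z\int\Psi(v/T)\,F(v)\,\overline{F(\rho v)}\,e\big(-v\cdot(x-\rho x')\big)\,dv\,.
\end{equation}
In particular, by lemma~\ref{lem:restriction} and the bound $|F|\leq1$,
\begin{equation}\label{meanpopularity}
\iint r_\rho\,d\mu\,d\mu\ \ll\ \frac1Z\int_{|v|\leq T}|F(v)F(\rho v)|^2\,dv\ \ll\ P^\e\,.
\end{equation}

The next two lemmas say that unpopular pairs contribute little to an exponential sum, and that a
pair is rarely popular at two ratios which are neither very close nor far apart.

\begin{lem}\label{lem:unpopular}
Let $\eta>0$ and $T\leq t\leq2T$. If $|f(x,x')|\leq1$, and if $f$ vanishes wherever $r_\rho>\eta$,
then
\[
\int\Big|\iint f(x,x')\,e\big(t(x-\rho x')\cdot y\big)\,d\mu(x)\,d\mu(x')\Big|\,d\nu(y)\ \ll\
P^\e\,(\eta\,\kappa^2)^{2/5}\,.
\]
\end{lem}

\pf We remove the absolute value by inserting a factor $f_1(y)$ of modulus one, and put
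$F_1=\widehat{f_1\nu}$. The left hand side is then at most $\int|F_1|\,d\lambda$, where $\lambda$ is
the image of $|f|\,\mu\times\mu$ under the map $(x,x')\mapsto t(x-\rho x')$. This measure has mass
at most $1$ and is supported in the ball of radius $30T$.

If a set of diameter at most $1/T$ contains the difference $x-\rho x'$ of a pair with
$r_\rho(x,x')\leq\eta$, then the pairs whose difference lies in that set have measure at most
$\eta ZT^{-d-2}$. Hence $\lambda(Q)\ll\eta ZT^{-d-2}$ for every unit cube $Q$. H\"older's inequality
and lemma~\ref{lem:restriction}, applied to $\nu$, give
\[
\Big(\int|F_1|\,d\lambda\Big)^{5/2}\ \leq\ \sum_Q\lambda(Q)\sup_Q|F_1|^{5/2}\ \ll\
P^\e\,\eta\,Z^2\,T^{-d-2}\ =\ P^\e\,\eta\,\kappa^2\,,
\]
as required. \bx

This already bounds the pairing at a single frequency. We have
$|\sigma(t)|^2\leq\int|F(ty)|^2d\nu(y)$, and $|F(ty)|^2$ is the integral of $e(t(x-x')\cdot y)$ over
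all pairs $(x,x')$. By (\ref{meanpopularity}), the pairs with $r_1>\kappa^{-1/2}$ have measure
$O(P^\e\kappa^{1/2})$. By the lemma, the others contribute $O(P^\e\kappa^{3/5})$. Thus
\begin{equation}\label{supbound}
|\sigma(t)|\ \ll\ P^\e\,\kappa^{1/4}\ =\ P^\e\max(1/T,\,T/P^2)^{d/8}\qquad(T\leq t\leq2T)\,.
\end{equation}

\begin{lem}\label{lem:tworatios}
Suppose $1\leq L\leq T/P$. If $\rho_1,\rho_2\in[\frac12,2]$ and $L/T\leq|\rho_1-\rho_2|\leq1/L$,
then
\[
\iint r_{\rho_1}\,r_{\rho_2}\,d\mu\,d\mu\ \ll\ P^\e\,L^{-2d/5}\,.
\]
\end{lem}

\pf In this proof $v$ and $v'$ range over the ball of radius $T$ about the origin, and
\[
\xi\ =\ v+v'\,,\qquad \xi'\ =\ \rho_1v+\rho_2v'\,,\qquad \beta\ =\ |\rho_1-\rho_2|\,,\qquad
\Phi\ =\ |F|^{5/2}\,.
\]
We multiply the two majorants (\ref{majorant}) and integrate over $x$ and $x'$. That bounds the left
hand side by a constant multiple of
\[
\frac1{Z^2}\iint\big|F(v)\,F(\rho_1v)\,F(v')\,F(\rho_2v')\,F(\xi)\,F(\xi')\big|\,dv\,dv'\,.
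\]
By H\"older's inequality this is at most $Z^{-2}I_1^{2/5}I_2^{3/5}$, with
\[
\begin{aligned}
I_1\ &=\ \iint\Phi(\xi)\,\Phi(\xi')\,\Phi(v)^{1/2}\,\Phi(v')^{1/2}\,dv\,dv'\,,\\
I_2\ &=\ \int\Phi(v)^{1/3}\,\Phi(\rho_1v)^{2/3}\,dv\ \int\Phi(v')^{1/3}\,\Phi(\rho_2v')^{2/3}\,dv'\,.
\end{aligned}
\]
Lemma~\ref{lem:restriction} gives $I_2\ll P^\e Z^2$. It remains to show that
$I_1\ll P^\e Z^2L^{-d}$.

We bound $\Phi(v)^{1/2}\Phi(v')^{1/2}$ by $\Phi(v)+\Phi(v')$. By symmetry it suffices to treat the
term $\Phi(v')$, for which we use $\xi$ and $v'$ as variables. When $\xi$ is fixed,
$\xi'=\rho_1\xi+(\rho_2-\rho_1)v'$ stays in a ball of radius $\beta T$. The $v'$ for which $\xi'$
lies in a given unit cube form a cube of side $1/\beta$. Both $\beta T$ and $1/\beta$ lie between
$1$ and $T$. Two applications of lemma~\ref{lem:restriction} therefore give
\[
\int\Phi(\xi')\,\Phi(v')\,dv'\ \ll\ P^\e\Lambda(\beta T)\Lambda(1/\beta)\ =\
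P^\e\,T\max\Big(1,\frac{\beta T}P\Big)^d\max\Big(1,\frac1{\beta P}\Big)^d.
\]
The product of $\beta T/P$ and $1/(\beta P)$ is $T/P^2\leq1$, so at most one of the two maxima
exceeds $1$. Our hypotheses imply that neither exceeds $T/(PL)$. The last expression is thus at most
$P^\e\,T\,(T/(PL))^d=P^\e ZL^{-d}$. Integrating against $\Phi(\xi)$ over $|\xi|\leq2T$ contributes a
further factor $O(P^\e Z)$. \bx

\section{Large values}\label{sec:large}

The saving in lemma~\ref{lem:tworatios} is a power of $L$ which grows with the dimension. Arranging
for its hypothesis costs only the factor $L^2$. The following estimate exploits this disparity.

\begin{lem}\label{lem:largevalues}
Suppose $P^{3/2}\leq T\leq P^2$, and let $t_1,\dots,t_J\in[T,2T]$ be at mutual distance at least
$1$. Then
\[
\sum_{j=1}^J|\sigma(t_j)|\ \ll\ P^\e J^{\theta}\,,\qquad \theta\ =\ \frac1{2p}+\frac{60p}d\,.
\]
\end{lem}

\pf We put
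\[
\ell\ =\ 2p\,,\qquad \eta\ =\ J^{-5\ell/2}\,,\qquad L\ =\ J^{15\ell/d}\,.
\]
Since $J\leq2T$ and $15\ell/d\leq1/8$, we have $L\leq T^{1/3}\leq T/P$. We number the $t_j$ in
increasing order, sort them by the residue of $j$ modulo $\lceil2L\rceil$, and cut $[T,2T]$ into
$\lceil L\rceil$ equal intervals. This divides the $t_j$ into $O(L^2)$ classes, such that
$2L\leq|t-t'|\leq T/L$ for any two distinct members of one class. As $L^2J^{1/\ell}=J^\theta$,
H\"older's inequality and (\ref{pairing}) reduce the lemma to the assertion that each class
$\mathcal T$ satisfies
\begin{equation}\label{classbound}
\int\Big(\sum_{t\in\mathcal T}|F(ty)|\Big)^{\ell}\,d\nu(y)\ \ll\ P^\e J\,.
\end{equation}

Fix $t\in\mathcal T$. For $t'\in\mathcal T$, let $A(t')$ be the set of pairs $(x,x')$ with
$r_{t'/t}(x,x')>\eta$. Lemma~\ref{lem:tworatios} applies to the ratios $t'/t$ and $t''/t$ whenever
$t'\neq t''$, and shows that
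\[
(\mu\times\mu)\big(A(t')\cap A(t'')\big)\ \ll\ P^\e\,\eta^{-2}L^{-2d/5}\ =\ P^\e J^{-\ell}\,.
\]
Let $K(x,x')$ count the $t'\in\mathcal T$ for which $(x,x')\in A(t')$. Summing over $t'\neq t''$, we
see that $K(K-1)$ has integral $O(P^\e J^{2-\ell})$. Since $K$ is an integer between $0$ and $J$, it
satisfies $K^{\ell-1}\leq1+J^{\ell-2}K(K-1)$. Hence
\begin{equation}\label{overlap}
\iint K^{\ell-1}\,d\mu\,d\mu\ \ll\ P^\e\,.
\end{equation}

Now let $t'_1,\dots,t'_{\ell-1}\in\mathcal T$, and expand
\[
F(ty)\prod_{i=1}^{\ell-1}\overline{F(t_i'y)}\ =\
\int e\Big(\big(tx-\textstyle\sum_it_i'x_i\big)\cdot y\Big)\,d\mu(x)\,d\mu(x_1)\cdots d\mu(x_{\ell-1})\,.
\]
We partition the domain of integration into $\ell$ regions. For $1\leq i\leq\ell-1$, the $i$-th
region is that on which $i$ is the first index with $(x,x_i)\notin A(t_i')$. There we freeze all
variables other than $x$ and $x_i$. The frozen variables contribute a factor of modulus one, which
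does not involve $x$ or $x_i$. The indicator function of the region becomes a function of $(x,x_i)$
to which lemma~\ref{lem:unpopular} applies, with $\rho=t_i'/t$. The integral over the $i$-th region
therefore has $L^1(\nu)$ norm $O(P^\e\eta^{2/5})=O(P^\e J^{-\ell})$.

On the remaining region $(x,x_i)\in A(t_i')$ for all $i$, and we bound the integral by the measure
of the region. When we sum over $t'_1,\dots,t'_{\ell-1}$, these measures add up to
\[
\int\Big(\int K(x,x')\,d\mu(x')\Big)^{\ell-1}d\mu(x)\ \leq\ \iint K^{\ell-1}\,d\mu\,d\mu\ \ll\ P^\e\,,
\]
by (\ref{overlap}). There are at most $J^{\ell-1}$ tuples $(t_i')$, so altogether
\[
\int|F(ty)|\,\Big(\sum_{t'\in\mathcal T}|F(t'y)|\Big)^{\ell-1}d\nu(y)\ \ll\ P^\e\,.
\]
Summation over $t\in\mathcal T$ yields (\ref{classbound}). \bx

Let $q=p/(p-1)$ denote the exponent conjugate to $p$. The hypothesis $d\geq128p^2$ implies
$(60p+8)/d\leq1/(2p)$, and hence
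\begin{equation}\label{numerology}
(1-\theta)(1-8/d)\ \geq\ 1-\theta-8/d\ \geq\ 1/q\,.
\end{equation}

\begin{lem}\label{lem:meanvalue}
For $\frac12P^{1/2}\leq T\leq P^2$,
\[
\int_T^{2T}|\sigma(t)|^q\,dt\ \ll\ P^\e\,(T/P^2)^q\,.
\]
\end{lem}

\pf If $T\leq P^{3/2}$, then $\sigma(t)\ll P^{-d/16+\e}\ll P^{-31}$ by (\ref{supbound}), which is
more than enough. Otherwise we cut $[T,2T]$ at the integers, and pick in each of the resulting
intervals a point where $|\sigma|$ attains its maximum. We treat the even and the odd numbered
intervals separately, so that the chosen points are at mutual distance at least $1$. Let
$\sigma_1\geq\sigma_2\geq\cdots$ be the values of $|\sigma|$ at these points.
Lemma~\ref{lem:largevalues} implies $\sigma_J\ll P^\e J^{\theta-1}$, and (\ref{supbound}) implies
$\sigma_J\ll P^\e(T/P^2)^{d/8}$. We take the geometric mean of these two bounds, with weights
$1-8/d$ and $8/d$. In view of (\ref{numerology}),
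\[
\sigma_J\ \ll\ P^\e\,(T/P^2)\,J^{-1/q}\,.
\]
The lemma follows when we raise this to the power $q$ and sum over $J\leq2T$. \bx

We can now return to the lattice $\G$. Recall that $P^2=X$ and that $\mathcal F$ has finite volume.
Lemma~\ref{lem:unfolding} shows that $S(t)\ll X^d$. Suppose $X^{1/4}\leq T\leq X/4$ and
$T\leq t\leq2T$. In the formula of that lemma, the range $|\tau|>T/2$ contributes $O(1)$, and in the
remaining range $T/2\leq t+\tau\leq4T$. The constant in lemma~\ref{lem:meanvalue} does not depend on
the two measures, so Minkowski's inequality gives
\begin{equation}\label{Sbound}
\int_T^{2T}|S(t)|^q\,dt\ \ll\ X^{dq+\e}\,(T/X)^q\,.
\end{equation}

The function $m$ of (\ref{multiplier}) vanishes for $|\alpha|\leq X^{-3/4}$, and is
$O_A(|\alpha|^{-1}(1+H|\alpha|)^{-A})$ for every $A$. Since $H=X^\e$, the frequencies
$|\alpha|\geq1/4$ contribute $O(1)$ to the next integral. We split the others into dyadic ranges and
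use (\ref{Sbound}), along with $|S(-t)|=|S(t)|$:
\[
\int_\R|S(X\alpha)\,m(\alpha)|^q\,d\alpha\ \ll\ 1+\frac1X\sum_T\Big(\frac XT\Big)^q\int_T^{2T}|S(t)|^q\,dt
\ \ll\ X^{dq-1+\e}\log X\,.
\]
By the Hausdorff-Young inequality, the Fourier integral in (\ref{highpart}) has $L^p(\R)$ norm
$O(X^{d-1/q+\e})$ as a function of $Y$. Since $d-1/q=d-1+1/p$, it follows that
\[
\Big(\frac1X\int_{3X/4}^{3X}|N_H(Y)-M(Y)|^p\,dY\Big)^{1/p}\ \ll\ X^{d-1+\e}\ =\ X^{n-2+\e}\,.
\]
As we observed after (\ref{smoothcount}), this establishes theorem~\ref{mainthm}.

\begin{rem}
The bound $E(Y)\ll Y^{n-2+\e}$ for every $Y$ would follow from (\ref{Sbound}) with $q=1$. Our
argument does not reach that endpoint in any fixed dimension, because (\ref{numerology}) forces
$q>1$.
\end{rem}

\end{document}
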